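# The optimal crossing lemma for touching curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $n$ Jordan arcs in general position with $T$ touching pairs have $\Omega(T\log(T/n))$ intersection points. This settles a conjecture of Pach, Rubin and Tardos and is best possible. The best previous general bound was $\Omega(T(\log\log(T/n))^{1/504})$.

## 1. Introduction

A *curve* is a Jordan arc or a closed Jordan curve in the plane. A family of curves is in *general position* if any two have finitely many common points, no three share a point, and none passes through an endpoint of another. Two curves *touch* if they have exactly one common point and do not cross there. We write $n$ for the number of curves, $T$ for the number of touchings, and $X$ for the number of all intersection points. Logarithms are binary unless indicated.

### Previous results

Pach and Tóth [7] proved that $T\ge 10n$ touchings force $\Omega(T^2/n^2)$ crossing *pairs*, which is tight. For intersection *points*, Pach, Rubin and Tardos [6, Conjecture 1] conjectured that
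$$X/T=\Omega(\log (T/n)).$$
To my knowledge, the best previous results are the following.

- For arbitrary curves, $X/T=\Omega((\log\log (T/n))^{1/504})$ [6].
- For pairwise intersecting closed curves, $X/T=\Omega((\log\log n)^{1/12})$ [6]. This proved the Richter–Thomassen conjecture [8] that such families have $X\ge(1-o(1))n^2$.
- For graphs of continuous functions on $\mathbb R$, $X/T=\Omega(\sqrt{\log d/\log\log d})$, where $d=T/n$ [5].
- Fox, Frati, Pach and Pinchasi [2] obtained a logarithmic ratio for two families of such graphs, one lying entirely below the other. They also constructed $2m$ curves with $m^2$ touchings and $O(m^2\log m)$ intersection points.

Polynomial ratios are known under the additional assumption that every pair meets a bounded number of times [1].

### New results

**Theorem 1.** *There is an absolute constant $c>0$ such that every family of $n$ curves in general position with $T\geq 1$ touchings satisfies*
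$$X\ge c\,T\log(T/n).$$

Disjoint copies of the construction in [2] show that the order of magnitude is optimal for $T\ge 2n$. The convention about endpoints is harmless, since slightly shortening the arcs destroys at most $2n$ touchings.

**Corollary 2.**

(a) *If $T\ge4n$, there are $\Omega(T\log(T/n))$ proper crossing points.*

(b) *If the curves pairwise intersect, then $T=O(X/\log n)$. If they are also closed, then $X\ge(1-O(1/\log n))n^2$.*

### Method

One step resembles an argument of Pach and Tóth [7]: either many pairs of curves cross, or a small deletion leaves a configuration governed by planarity. Here a similar dichotomy is applied at every scale, to pairs of curves that meet twice. As in [7], we count curves rather than points, and we use random sampling to reach a tractable case.

We cut the curves into blocks containing $R^j$ touchings, where $R$ is a large constant, and count closed 4-walks in the touching graph of the blocks. If $X$ is small, planar separators force this count to grow by about $R^2$ per level. We show that at most levels it grows by only $O(R^{2-\eta})$, for an absolute $\eta>0$.

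Charging lenses across scales and trapping curves in triangles go back to [5]. The use of separators for this problem comes from [6]. Random curves serve as a boundary also in [1], and the second-moment count on dyadic blocks is in the spirit of Marcus and Tardos [4].

Besides Turán's theorem and elementary plane topology, the proof of Theorem 1 uses one external result.

**Separator theorem** (Lipton and Tarjan [3]). *From a planar graph with $N$ vertices one can delete $O(N/s)$ vertices so that every remaining component has at most $s^2$ vertices.*

## 2. Reduction to chords

Put $d=T/n$. Since $X\ge T$, we may assume that $d$ exceeds any prescribed constant. We may also assume that $X\le T\log d$. The arrangement is a finite plane graph, so we take all curves to be polygonal.

A *chord* of a closed topological disc is a simple arc in the disc that meets the boundary circle exactly in its ends.

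**Lemma 3.** *There are a family of oriented red and blue chords of a disc, in general position, and a set $E$ of touchings between them, such that:*

1. *$|E|\ge T/24$, and there are at most $X$ intersection points;*
2. *there are at most $Td^{-1/3}$ chords, each with at most $d^2$ intersection points;*
3. *at each point of $E$ a red chord touches a blue one, the blue chord lies on the right of the red chord, and the red chord lies on the left of the blue chord.*

*Proof.* Cut the curves into at most $3n$ arcs, each with at most $\lceil d\log d\rceil$ intersection points. Repeatedly delete arcs with fewer than $d/10$ touchings. At least $0.7T$ touchings remain.

Sample the remaining arcs independently with probability $\rho=d^{-1/2}$. Let $S$ consist of the sampled arcs and the arcs that touch no sampled arc. Then
$$\mathbb E|S|\le3n(\rho+e^{-\rho d/10})\le4\rho n.$$
Call a touching *exposed* if, on one of its arcs, no touching with a sampled arc lies strictly between it and one of the ends. The $i$th touching from a given end has this property with probability $(1-\rho)^{i-1}$. So the expected number of exposed touchings is at most $6n/\rho$. By Markov's inequality we can fix an outcome with $|S|\le12\rho n$ and at most $18T/\sqrt d$ exposed touchings.

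In each component of the intersection graph, $S$ is a dominating set. While this set is disconnected, two of its components can be joined by adding at most two vertices. We can therefore make it connected while at most tripling its size. Call the union of its arcs a *wall*. Together, the walls carry $O(T\log d/\sqrt d)$ intersection points.

Place each component of the arrangement on its own sphere and remove a thin open neighbourhood of its wall. The wall is connected, so what remains of the sphere is a disjoint union of closed discs. Discard the pieces of arcs that contain an end of their arc. All other pieces are chords. Their number is at most the number of intersection points on the walls, hence at most $Td^{-1/3}$.

A touching is lost only if it is exposed or lies on a wall, so at least $T/3$ survive. Join the discs into one by bands attached away from the ends of the chords. Finally, colour and orient the chords at random. Each touching satisfies condition 3 with probability $1/8$. ∎

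We call the elements of $E$ *contacts*. When we consider contacts on a fixed chord, we call that chord the *base* and order the contacts along it. The other chord through a contact $x$ is its *partner* $x^*$. Distinct contacts have distinct partners, and all partners lie on the same side of the base.

## 3. Good levels

Fix $R=2^r$, where $r$ is a sufficiently large absolute constant divisible by 16. We take $d$ large in terms of $R$. Put
$$\varepsilon=R^{-5},\qquad h=\lfloor\tfrac14\log_R d\rfloor,\qquad s=R^h.$$
To prove Theorem 1 it suffices to derive a contradiction from
$$X\le R^{-10}h|E|.\tag{1}$$

### Blocks

On each chord, set aside fewer than $s$ final contacts so that the number of the others is divisible by $s$. Cover those others by consecutive compact subarcs of the chord. Each subarc lies in the open disc, contains one contact, and has its ends on no other chord.

Group these subarcs dyadically into *blocks* of sizes $1,2,4,\dots,s$. The size $|I|$ of a block $I$ is its number of contacts. A *$j$-block* is a block of size $R^j$. The *children* of a $(j+1)$-block are the $R$ $j$-blocks it contains.

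A contact is *covered* if it lies in blocks on both its chords. At most $sTd^{-1/3}\le |E|/R$ contacts are uncovered.

The *weight* $w(I)$ is the number of other chords that meet $I$. Thus $|I|\le w(I)\le d^2$. Weight is monotone and subadditive.

### Arms, conflicts and braids

The following notions depend on a level $j$ with $5\le j\le h-3$. Put $k=R^j$.

Let $x$ be a covered contact on a given base. It splits the $(j+1)$-block of $x^*$ containing it into two *short arms*: the backward arm $x^-$ and the forward arm $x^+$. Let $w^*(x)$ be the weight of this block. Similarly, $x$ splits the $(j+3)$-block of $x^*$ containing it into two *long arms*.

- A covered contact $x$ is *regular* if, for both choices of base, each long arm of $x$ contains a block of weight at least $Rw^*(x)/8$.
- Distinct covered contacts $x,y$ on a common base *conflict* if $x^*$ meets both long arms of $y$, or $y^*$ meets both long arms of $x$.
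- Covered contacts $x<y$ on a common base are *braided* if $x^-\cap y^-$, $x^+\cap y^+$ and $x^+\cap y^-$ are all nonempty.
- A *braid* consists of five pairwise braided contacts in five different children of one $(j+1)$-block of the base.

The next lemma is our planarity obstruction.

**Lemma 4.** *If two disjoint braids occupy the same five $j$-blocks, then a contact of one conflicts with a contact of the other.*

*Proof.* Suppose $x<y<z$, the contacts $x,z$ are braided, and $y$ conflicts with neither. We claim that
$$y^*\cap x^-=\varnothing.\tag{2}$$
Each of $x^+\cup z^+$ and $x^+\cup z^-$ contains a path from $x$ to $z$. On the partners' side of the base, such a path separates $y$ from the boundary circle, so $y^*$ meets it. If $y^*$ met $x^-$, it would miss $x^+$. It would then meet both $z^+$ and $z^-$, a conflict. This proves (2).

Now let $x_1<\dots<x_5$ and $y_1<\dots<y_5$ be the braids, and suppose there is no conflict between them. Since $x_1<y_2<x_3<y_4$, the connected sets $x_1^-\cup x_3^-$ and $y_2^-\cup y_4^-$ intersect. So $x_i^-$ meets $y_l^-$ for some $i\in\{1,3\}$ and $l\in\{2,4\}$. If $i<l$, this contradicts (2) for $x_i<y_l<x_5$. Otherwise it contradicts (2) for $y_2<x_3<y_4$. ∎

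**Lemma 5.** *There are sets $E_0,\dots,E_{h-1}\subseteq E$, with $E_j$ empty unless $5\le j\le h-3$, such that*
$$\sum_j|E\setminus E_j|\le100h|E|/R$$
*and the following hold at each level $j$.*

- **(G1)** *Every $e\in E_j$ is regular.*
- **(G2)** *Every $e\in E_j$ conflicts with at most $\varepsilon k$ contacts of $E$.*
- **(G3)** *For $e\in E_j$ and either base through $e$, the $j$-block of the base containing $e$ has more than $2\varepsilon k$ regular contacts $g\in E$ with $w^*(g)\ge w^*(e)$.*
- **(G4)** *$E_j$ contains no braid.*

*Proof.* We count the contacts that must be deleted for each condition.

*(G1).* Put $v(I)=w(I)/|I|\ge1$. Call a child $I$ of $J$ *steady* if $1/2\le v(I)/v(J)\le2$. The function $\varphi(x)=x-\ln x$ is positive and nondecreasing on $[1,\infty)$, and
$$\varphi(x)-\varphi(y)-\varphi'(y)(x-y)=x/y-1-\ln(x/y).$$
The right side is nonnegative, and it exceeds $1/6$ when $x/y\notin[1/2,2]$. The weights of the children of $J$ sum to at least $w(J)$. Hence
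$$\sum_{I\text{ child of }J}|I|\varphi(v(I))-|J|\varphi(v(J))\ \ge\ \frac16\sum_{I\text{ unsteady child of }J}|I|.$$
The sum over all $J$ telescopes, and the weights of the $0$-blocks sum to at most $2X$. So the unsteady blocks of all levels have total size at most $12X$.

Let $I_1\subset I_2\subset I_3$ be the blocks of levels $j+1,j+2,j+3$ containing a contact on one of its chords. Suppose that $I_1$ and all children of $I_3$ are steady, and that $I_2$ is neither the first nor the last child of $I_3$. Then both neighbours $I'$ of $I_2$ satisfy $v(I')\ge v(I_1)/8$, that is, $w(I')\ge Rw(I_1)/8$. A covered contact for which this holds on both chords is regular.

Uncovered contacts and first or last children cost at most $5|E|/R$ per level. Unsteady blocks cost at most $12(R+1)X$ over all levels.

*(G2).* If $x^*$ meets both long arms of $y$, then $y$ lies on an arc $\lambda\subset y^*$ between two consecutive intersections with $x^*$. Its number $|\lambda|$ of contacts is at most $R^{j+3}$. The pair $(\lambda,y)$ determines $x^*$ and the base, hence determines $x$.

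There are at most $2X$ arcs between consecutive intersections of two chords. So the number of violations of (G2), over all levels, is at most
$$\sum_\lambda\ \sum_{j:\,R^{j+3}\ge|\lambda|}\frac{2|\lambda|}{\varepsilon R^j}\le 8R^8X.$$

*(G3).* Each $j$-block has at most $2\varepsilon k$ regular contacts violating the condition there: consider the one with the smallest $w^*$. This costs at most $4\varepsilon|E|$ per level.

*(G4).* In each $(j+1)$-block, take a maximal family of disjoint braids among the contacts not yet deleted, and delete them. By (G2) and Lemma 4, at most $5\varepsilon k+1\le6\varepsilon k$ of these braids occupy any given five children. So we delete at most $5R^5\cdot6\varepsilon k=30k$ contacts from the block. There are at most $2|E|/(Rk)$ such blocks, so the cost is at most $60|E|/R$ per level.

The seven omitted levels cost $7|E|$. The lemma follows from (1), since $h$ is large. ∎

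## 4. A dense homogeneous set

**Lemma 6.** *There are a set $F$ of covered contacts and a set $\mathcal J$ of at least $(1-200/R)h$ levels with the following properties.*

- **(F1)** *$F\subseteq E_j$ for all $j\in\mathcal J$.*
- **(F2)** *$|F|\ge2^{-40h}s^2$, and at most $2^hs$ of the $h$-blocks meet $F$.*
- **(F3)** *For each $j<h$ and each colour, $\lfloor2\log_Rw(I)\rfloor$ is the same for all $(j+1)$-blocks $I$ of that colour that meet $F$.*
- **(F4)** *The boundary circle splits into two arcs. One contains the ends of all red chords meeting $F$, and the other contains the ends of all blue chords meeting $F$.*

*Proof.* Let $E'$ consist of the contacts lying in all but at most $200h/R$ of the sets $E_j$. By Lemma 5, $|E'|\ge|E|/2$.

Form the plane graph whose vertices are the intersection points, with consecutive points of a chord adjacent. By the separator theorem and (1), deleting $O(h|E|/s)$ vertices leaves components with at most $s^2$ vertices. At least $|E|/4$ contacts of $E'$ survive. The deleted vertices cut the chords into $O(h|E|/s)$ *strands*, and each strand meets at most one component.

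Some component therefore has $t$ contacts of $E'$ and $m\geq 1$ strands, with $t=\Omega(ms/h)$. Since $t\le s^2$ and $t\le m^2$, we get
$$m=O(hs),\qquad t=\Omega(s^2/h^2),\qquad t/m^2=\Omega(h^{-2}).$$
A strand with $u$ contacts meets at most $u/s+2$ of the $h$-blocks of its chord. So the $t$ contacts lie in at most $2s+2m=O(hs)$ of the $h$-blocks.

The ends of the chords through these $t$ contacts divide the circle into at most $2m$ elementary arcs. The ends of two touching chords do not interleave. Each contact thus determines two *gaps*: the arcs between its four ends that join a red end to a blue end. A gap determines its contact.

At most $t/2$ arcs of the circle consist of at most $t/(4m)$ elementary arcs. Hence at least $t/2$ contacts have both gaps longer than this. Choose two elementary arcs independently and uniformly. For each such contact, with probability at least $(t/(8m^2))^2$, the clockwise arc from the first midpoint to the second contains both its red ends and neither of its blue ends. So some set of $\Omega(s^2/h^6)$ of our contacts satisfies (F4).

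Classify these contacts by the set $\{j:e\in E_j\}$ and by the two sequences of integers in (F3). Since $d^2\le R^{9h}$, each sequence is a nondecreasing sequence of length $h$ in $\{0,\dots,18h\}$. There are at most $2^h\binom{19h}{h}^2\le2^{39h}$ classes. Let $F$ be a largest class, and let $\mathcal J$ be its set of levels. ∎

## 5. The geometry of common neighbours

### Envelopes

Draw the disc as a rectangle, preserving its orientation. By (F4), we may put the red ends of the chords meeting $F$ on its top side and the blue ends on its bottom side. Place it inside a larger rectangle.

Prolong each of these red chords from its left end diagonally up to the left side of the large rectangle, and from its right end diagonally up to the right side. Prolong the blue chords downwards in the same way. This creates no red–blue intersections. Weights and conflicts still refer to the original chords.

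A *traversal* is a simple polygonal arc across the large rectangle from its left side to its right side. It separates a lower part from an upper part. Write $\gamma\preceq\gamma'$ if the lower part of $\gamma$ is contained in that of $\gamma'$. We use two elementary facts.

- **(O1)** If $\gamma\preceq\gamma'$, their common points occur in the same order on both. Every $\gamma''$ with $\gamma\preceq\gamma''\preceq\gamma'$ contains these points.
- **(O2)** Two prolonged chords $a,a'$ have a greatest lower bound $a\wedge a'$ and a least upper bound $a\vee a'$. Both are traversals contained in $a\cup a'$.

For (O1), join two common points to the bottom side by disjoint arcs in the lower part of $\gamma$. On either traversal, their order is the order of the feet of these arcs. A common point also lies in the closure of the lower part of $\gamma''$ but not in that part, so it lies on $\gamma''$. For (O2), take the boundaries of the faces adjacent to the bottom and top sides.

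If a red chord $a$ and a blue chord $b$ share a contact of $F$, then $b\preceq a$. By Lemma 3(3), both are oriented from left to right.

### Rungs

Fix $j\in\mathcal J$ and put $k=R^j$. For $0\le p,q\le r$, define a bipartite graph $G_{p,q}$. Its vertices are the red blocks of size $2^pk$ and the blue blocks of size $2^qk$ on the chords meeting $F$. Two blocks are adjacent if they share a contact of $F$.

Let $A\ne A'$ be red vertices with a common neighbour. Since touching chords meet only once, $A$ and $A'$ lie on distinct chords $a,a'$. We call their common neighbours *rungs*. By (O1) and (O2), the two contacts of a rung lie on $a\wedge a'$. They bound a subarc of $a\wedge a'$, the *interval* of the rung.

A rung is *inner* if it is the middle one of five rungs with pairwise disjoint intervals. Otherwise it is *outer*. Two rungs, possibly equal, are *twins* if on $a\wedge a'$ both their contacts with $A$ precede both their contacts with $A'$, or vice versa.

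**Lemma 7.**

(a) *The two contacts of an inner rung are braided, with the blue chord as base.*

(b) *The outer rungs split into at most eight classes of pairwise twins.*

*Proof.* (a) Let $B_1,\dots,B_5$ be five rungs with disjoint intervals, in order. The interval of $B_i$ is a connected subset of $a\cup a'$ meeting both chords, so it contains a point $z_i\in a\cap a'$. By (O1), the points $z_2,z_3,z_4$ lie between the contacts of $B_1$ and $B_5$ on each of $a,a'$. They therefore lie in $A\cap A'$. If $x<y$ are the contacts of $B_3$, then (O1) gives
$$z_2\in x^-\cap y^-,\qquad z_3\in x^+\cap y^-,\qquad z_4\in x^+\cap y^+.$$

(b) Let $\ell^-(B)$ be the largest number of pairwise disjoint rung intervals entirely before the interval of $B$. Define $\ell^+(B)$ similarly with intervals after it. An outer rung has $\ell^-\in\{0,1\}$ or $\ell^+\in\{0,1\}$. Rungs with the same $\ell^-$ have intersecting intervals, and so do rungs with the same $\ell^+$. This gives four classes of pairwise intersecting intervals. Split each according to whether the contact with $A$ comes first. ∎

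Exchanging the colours and reflecting in a horizontal line preserves our setting. So does reflecting in a vertical line and reversing all orientations.

**Lemma 8.** *Suppose that at level $j$ the blue value in (F3) is at least the red value. Then in $G_{r,r}$, the contacts with $A$ of any set of pairwise twin rungs lie in at most two $j$-blocks. The same holds for $A'$.*

*Proof.* Suppose three pairwise twins have contacts $e<e_0<e'$ in different $j$-blocks of $A$. Take $a$ as the base. Let $B,B'$ be the rungs through $e,e'$, and let $f,f'$ be their contacts with $A'$. By symmetry, assume that $e,e'$ precede $f,f'$ on $\gamma=a\wedge a'$.

By (G2) and (G3), the $j$-block of $e_0$ contains a regular contact $g$ with $w^*(g)\ge w^*(e_0)$ that conflicts with neither $e$ nor $e'$. We have $e<g<e'$.

Let $H$ be the union of $A\cup A'\cup B\cup B'$ and all bounded components of its complement in the plane. Then $H$ is closed and contains the inside of every Jordan curve in $H$.

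*Step 1: no long arm of $e$, $g$ or $e'$ is contained in $H$.*

Every chord reaches the boundary of the disc, so a chord meeting $H$ meets one of the four blocks. Each of their own four chords is counted in the weight of an adjacent block. If $\sigma$ is the blue value in (F3), every block contained in $H$ therefore has weight at most
$$w(A)+w(A')+w(B)+w(B')<4R^{(\sigma+1)/2}.$$
By regularity, each of the six long arms contains a block of weight at least $R^{1+\sigma/2}/8$. This is larger, since $R\ge2^{16}$.

Call $x<y$ in $\{e,g,e'\}$ *tied* if the subarc $a[x,y]$, together with initial parts of their forward long arms, forms a Jordan curve in $H$. The inside of this triangle lies below $a$.

*Step 2: tied contacts conflict.*

The chord $x^*$ meets the forward long arm of $y$ at the third vertex of the triangle. The backward long arm of $y$ starts into the triangle, since at $y$ it lies between $a[x,y]$ and the forward arm. By Step 1 it must leave the triangle. It meets neither $a$ nor the forward arm again, so it meets $x^*$.

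*Step 3: $e$ and $e'$ are tied.*

Let $\beta\subset B$ join $e$ to $f$, and let $\beta'\subset B'$ join $e'$ to $f'$. By (O1), these are initial parts of the forward arms. If they meet, we are done.

Suppose they are disjoint. Both lie below $\gamma$ and meet it only at their ends, so the order on $\gamma$ is $e,e',f',f$. The arcs $\gamma[e,e']$, $\beta'$, $\gamma[f',f]$ and $\beta$ bound an open region $Q$ below $\gamma$.

We claim that $Q\subseteq H$. In the boundary of $Q$, replace $\gamma[e,e']$ by $a[e,e']$ and $\gamma[f',f]$ by $a'[f',f]$. All four of these arcs avoid the lower part of $\gamma$, so winding numbers about points of $Q$ do not change. We obtain a closed curve in $A\cup A'\cup B\cup B'$ with winding number $\pm1$ about every point of $Q$. This proves the claim.

After passing $f'$, the forward long arm of $e'$ enters $Q$, since it leaves $f'$ between $\beta'$ and $\gamma[f',f]$. By Step 1 it must reach the boundary of $Q$ again. It cannot meet itself or meet $a\cup a'$ again, so it meets $\beta$. Thus $e,e'$ are tied.

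*Step 4: the contradiction.*

The forward long arm of $g$ starts into the triangle of $e,e'$. By Step 1 it reaches one of the two blue sides. Following it to the first such point shows that $g$ is tied to $e$ or to $e'$. By Step 2, this contradicts the choice of $g$. ∎

## 6. Counting closed 4-walks

We keep $j\in\mathcal J$ fixed. Let $\kappa(U,U')$ denote the number of common neighbours of $U,U'$ in the graph under discussion. For $G_{p,q}$ put
$$M(p,q)=\sum_{A,A'\text{ red}}\kappa(A,A')^2=\sum_{B,B'\text{ blue}}\kappa(B,B')^2.$$
The sums run over ordered pairs, including equal ones. Both count the quadruples $(A,A',B,B')$ with all four red–blue adjacencies.

Let $o(A,A')$ be the number of outer rungs of $A,A'$, and put
$$Z(p,q)=\sum_{A\ne A'}o(A,A')^2.$$

**Lemma 9.** $M(p,q)\le32M(p,0)+2^{10}Z(p,q)$.

*Proof.* Fix blue vertices $B,B'$. Call two of their common neighbours $A,A'$ *close* if their contacts with $B$ lie in one $j$-block of $B$, and their contacts with $B'$ lie in one $j$-block of $B'$. Join $A$ to $A'$ if they are not close and both $B$ and $B'$ are inner rungs of $A,A'$.

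This auxiliary graph has no clique of size 17. Such a clique would give 17 distinct pairs of $j$-blocks, hence five distinct $j$-blocks on $B$ or on $B'$. By Lemma 7(a) we would get a braid in $F$, contrary to (G4).

By Turán's theorem, at least $\kappa(B,B')^2/16$ ordered pairs $(A,A')$ are not joined. Sum over $B,B'$. The quadruples with $A,A'$ close number exactly $M(p,0)$. In every other unjoined quadruple, $A\ne A'$ and one of $B,B'$ is an outer rung. Writing $M=M(p,q)$ and $Z=Z(p,q)$, we get
$$\frac M{16}\le M(p,0)+2\sum_{A\ne A'}o(A,A')\kappa(A,A')\le M(p,0)+2\sqrt{ZM}.$$
Now use $2\sqrt{ZM}\le M/32+32Z$. ∎

Put $\theta=1-2^{-15}$ and $\eta=-\frac1{16}\log\theta$. Then $0<\eta<1$, and $\eta$ does not depend on $R$.

**Lemma 10.** *Both $M(0,r)$ and $M(r,0)$ are at most $2R^{2-\eta}M(0,0)$.*

*Proof.* By symmetry it suffices to treat $M(0,r)$.

We first define *diagonal* pairs $(B,B')$ of blue blocks of equal size. If the blocks lie on the same chord, the pair is diagonal when $B=B'$. Suppose they lie on distinct chords $b,b'$. The *span* of either block is the smallest subarc of $b\vee b'$ containing those of its contacts that lie on $b\vee b'$; it may be empty. The pair is diagonal when the two spans intersect.

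By (O1), different blocks of $b$ of a given size have disjoint spans, and the same holds for $b'$. Two families, each of at most $u$ disjoint intervals, have at most $2u$ intersecting pairs. Consequently:

$(*)$ Inside any pair of blocks of size $2^{q+16}k$, at most a fraction $2^{-15}$ of the pairs of blocks of size $2^qk$ are diagonal.

Next, twins form a diagonal pair. For distinct twin rungs we have $b\vee b'\preceq a\wedge a'$. By (O1), their four contacts lie on both envelopes in the same order. The two rung intervals overlap on $a\wedge a'$, so the spans overlap on $b\vee b'$.

Let $D_q$ be the sum of $\kappa(B,B')^2$ over the diagonal pairs of $G_{0,q}$. Lemma 7(b) and Cauchy–Schwarz give $Z(0,q)\le8D_q$. By Lemma 9,
$$M(0,q)\le32M(0,0)+2^{13}D_q.\tag{3}$$

Let $\psi(U,U')=\kappa(U,U')$ on the ordered pairs of blue vertices of $G_{0,0}$. A pair $(B,B')$ of blocks of size $2^qk$ corresponds to a square of $4^q$ such pairs. The sum of $\psi$ over this square is $\kappa(B,B')$ in $G_{0,q}$.

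Let $\psi_q$ be obtained by averaging $\psi$ over each of these squares. In the $\ell^2$ norm,
$$\mu_q:=\|\psi_q\|^2=4^{-q}M(0,q).$$
Averaging is an orthogonal projection, so
$$\|\psi_q-\psi_{q+16}\|^2=\mu_q-\mu_{q+16}\ge0.$$
Let $\Delta$ be the union of the diagonal squares of side $2^q$. For $q\le r-16$, property $(*)$ gives
$$4^{-q}D_q=\|\psi_q\mathbf 1_\Delta\|^2\le2\|\psi_q-\psi_{q+16}\|^2+2\|\psi_{q+16}\mathbf 1_\Delta\|^2\le2(\mu_q-\mu_{q+16})+2^{-14}\mu_q.$$
Substituting in (3), we obtain
$$\mu_q\le32\cdot4^{-q}\mu_0+2^{14}(\mu_q-\mu_{q+16})+\mu_q/2,$$
that is,
$$\mu_{q+16}\le\theta\mu_q+2^{-9}4^{-q}\mu_0.$$
Iteration yields
$$\mu_r\le\theta^{r/16}\mu_0\Bigl(1+2^{-9}\sum_{i\ge0}4^{-16i}\theta^{-i-1}\Bigr)\le2R^{-\eta}\mu_0.$$
Since $M(0,r)=R^2\mu_r$, the lemma follows. ∎

**Proposition 11.** $M(r,r)\le2^{17}R^{2-\eta}M(0,0)$.

*Proof.* Exchanging the colours if necessary, we may apply Lemma 8. Together with Lemma 7(b), it shows that the outer rungs of a pair $A,A'$ in $G_{r,r}$ have their contacts in at most $8\cdot2\cdot2=32$ pairs of red $j$-blocks. By Cauchy–Schwarz,
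$$o(A,A')^2\le32\sum_{U\subset A,\ U'\subset A'}\kappa(U,U')^2,$$
where $U,U'$ are $j$-blocks and $\kappa$ is taken in $G_{0,r}$. Hence $Z(r,r)\le32M(0,r)$. Lemma 9 now gives
$$M(r,r)\le32M(r,0)+2^{15}M(0,r),$$
and Lemma 10 completes the proof. ∎

## 7. Proofs of the main results

**Proof of Theorem 1.** For $0\le j\le h$, consider the bipartite graph that $F$ defines on the $j$-blocks. Let $M_j$ count its quadruples $(A,A',B,B')$ with all four red–blue adjacencies. At level $0$ the graph is a matching, so $M_0=|F|$.

Merging the blocks of one colour in groups of $R$ multiplies the count by at most $R^2$. Indeed, each new codegree of a pair of that colour is a sum of $R^2$ old codegrees, and Cauchy–Schwarz applies. So $M_{j+1}\le R^4M_j$ at every level.

For $j\in\mathcal J$, Proposition 11 gives $M_{j+1}\le2^{17}R^{2-\eta}M_j$. There are at most $200h/R$ other levels, and each costs an extra factor of at most $R^3$. Hence
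$$M_h\le|F|\,s^2\bigl(2^{17}R^{-\eta+600/R}\bigr)^h.\tag{4}$$

By two applications of Cauchy–Schwarz, a bipartite graph with $|F|$ edges and parts of sizes $n_1,n_2$ has at least $|F|^4/(n_1n_2)^2$ such quadruples. Discarding isolated vertices and using (F2), we get
$$M_h\ge\frac{|F|^4}{(2^hs)^4}\ge|F|\,s^2\,2^{-124h}.\tag{5}$$

Together, (4) and (5) give $R^{\eta-600/R}\le2^{141}$. This is false for a sufficiently large constant $R$. So (1) fails, and
$$X>R^{-10}h|E|\ge R^{-10}hT/24=\Omega(T\log d).\qquad∎$$

**Proof of Corollary 2.** (a) Perturb away all intersection points that are neither touchings nor proper crossings. Then $X=T+Y$, where $Y$ is the number of proper crossings. If $c\log(T/n)\ge2$, Theorem 1 gives $Y\ge X/2$, and we are done.

Otherwise $T/n$ is bounded. Cut one curve at each crossing, and open any remaining closed curves. This leaves at most $n+Y$ pairwise noncrossing arcs with $T$ touchings. The touching graph of such a family is planar [7], so $T\le3(n+Y)$. Thus $Y\ge T/12$, which suffices.

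(b) We have $X\ge\binom n2$. If $T\le n^{3/2}$, then $T=O(X/\sqrt n)$. Otherwise Theorem 1 gives $T=O(X/\log n)$. Two intersecting closed curves that do not touch have at least two common points. So for closed curves $X+T\ge n(n-1)$, and the last assertion follows. ∎
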